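\documentclass{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\proet}{\mathrm{pro\acute et}}
\newcommand{\wt}{\widetilde}
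\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hodge--Tate functions on $p$-adic character varieties]{Hodge--Tate functions on $p$-adic character varieties and a non-abelian Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective curve of genus $g\geq2$ over a finite extension $K$ of $\Q_p$, and let $n\geq 2$. The Galois group of $K$ acts on the rigid analytic $\SL_n$-character variety of the geometric fundamental group of $X$. We determine all analytic functions on its identity component over $\mathbb C_p$ that transform by a power of the cyclotomic character: they are the polynomials on the Hitchin base. We deduce that this rigid space with its Galois action determines $X$, unless $(g,n)=(2,2)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hodge--Tate theory of non-abelian cohomology}
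Let $K$ be a finite extension of $\Q_p$, let $C=\mathbb C_p$, and let $X$ be a smooth projective geometrically connected curve of genus $g\geq 2$ over $K$. For $n\geq2$, the semisimple continuous representations $\pi_1(X_C)\to\SL_n(C)$ up to conjugation form a rigid space over $C$. This is the first \'etale cohomology of $X_C$ with coefficients in $\SL_n$. Let $\M=\M_X$ be the connected component of the trivial representation. The group $G_K$ acts semilinearly on $\M$.

We call $f\in\O(\M)$ a \emph{Hodge--Tate function of weight} $w\in\Z$ if $\sigma f=\eps(\sigma)^wf$ for all $\sigma\in G_K$, where $\eps$ is the cyclotomic character. For abelian coefficients, such eigenvectors are what the Hodge--Tate decomposition computes.

\begin{question}\label{q:main}
What are the Hodge--Tate functions on $\M$? Does $\M$ with its Galois action determine $X$?
\end{question}

In rank one, the character variety depends only on the Tate module of the Jacobian. It cannot distinguish curves whose Jacobians are related by an isogeny of degree prime to $p$. It also has many Hodge--Tate functions: the logarithm, followed by the projection to $H^1(X_C,\O)$, gives $g$ independent ones of weight $0$.

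For $\SL_n$, Hodge--Tate functions are supplied by Heuer's $p$-adic Hitchin morphism \cite{HeuerModuli}
\[
h\colon\M\to A,\qquad A:=\bigoplus_{i=2}^nH^0(X,\Omega^{i}).
\]
We grade the ring $K[A]$ of polynomial functions by giving the linear forms on $H^0(X,\Omega^i)$ degree $i$. Our main result says that there are no further examples.

\begin{theorem}[\S\ref{s:proof}]\label{t:main}
Pullback along $h$ is an isomorphism of graded $K$-algebras
\[
K[A]\xrightarrow{\ \sim\ }\bigoplus_{w\in\Z}\big(\O(\M)(-w)\big)^{G_K}.
\]
In particular, $\O(\M)^{G_K}=K$.
\end{theorem}

\subsection{An integrable system}
The irreducible locus of $\M$ has dimension $2N$, where $N=(n^2-1)(g-1)=\dim A$. It carries Goldman's symplectic form \cite{Goldman}. As a symplectic space it depends only on $g$ and $n$. The Galois action singles out a completely integrable system on it.

\begin{corollary}[\S\ref{s:proof}]\label{c:integrable}
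The Hodge--Tate functions on $\M$ span a polynomial algebra in $N$ variables, and any two of them Poisson commute.
\end{corollary}

\subsection{A Torelli theorem}
Theorem~\ref{t:main} reconstructs $h$ from the Galois action. This lets us answer the second half of Question~\ref{q:main}.

\begin{theorem}[\S\ref{s:torelli}]\label{t:torelli}
Assume that $(g,n)\neq(2,2)$, and let $Y$ be a second curve as above. Every $G_K$-equivariant isomorphism $\M_X\cong\M_Y$ of rigid spaces over $C$ induces an isomorphism $X\cong Y$ over $K$.
\end{theorem}

The exception is necessary. In genus $2$ the hyperelliptic involution acts trivially on $\SL_2$-characters, so $\M_X$ is unchanged by quadratic twists of $X$.

\subsection{The method}
The fibres of $h$ are not proper, and the difficulty is to show that a Hodge--Tate function $f$ is constant along them. We expand $f$ along a Galois-stable analytic curve $\cL$ of diagonal representations, whose Higgs fields are multiples of one differential $\omega$.

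Cutting and regluing the associated pro-\'etale vector bundles around two zeros of $\omega$ defines an action of $\mathbb G_m$ on the formal neighbourhood of $\cL$. Galois acts on the non-trivial eigenspaces through Kummer cocycles of divisors supported on the zeros of $\omega$ and the base point. Near the origin of $\cL$ these cocycles are coboundaries of exponential functions. For suitable $\omega$, we show that these exponentials do not extend to $\cL$. It follows that $f$ is $\mathbb G_m$-invariant.

The derivative of $f$ along the fibres of $h$ is a differential on the spectral curve, and the invariance says that one of its periods vanishes. If this derivative were non-zero, a second use of the Galois action would give a non-zero algebraic family of differentials with the same property. The monodromy of the complex Hitchin fibration excludes this.

\subsection{Relation to previous work}
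We know of no earlier answer to either part of Question~\ref{q:main} for any $n\geq2$. The closest results are the following.
\begin{enumerate}
\item Over $\mathbb C$, functions on the moduli space of Higgs bundles come from the base of Hitchin's fibration \cite{Hitchin}, since that fibration is proper with connected fibres. Biswas--G\'omez \cite{BG} recover the curve from this space, and Biswas--G\'omez--Hoffmann--Logares \cite{BGHL} recover it from the Deligne--Hitchin space. The passage from the discriminant to the curve in \S\ref{s:torelli} is the argument of \cite{BG}.

\item The $p$-adic Simpson correspondence is due to Faltings \cite{Faltings}, and was developed by Abbes--Gros--Tsuji \cite{AGT} and Heuer \cite{HeuerSimpson}. We use it through the canonical Higgs field of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. Our vector fields and our regluing are instances of twisting by line bundles on the spectral curve, as in \cite{HeuerSimpson,HX}. The Poisson commutativity of the components of $h$ follows quickly from this theory. Lemma~\ref{l:small} is a form of Faltings' construction of representations from small Higgs bundles. Representations with nilpotent Higgs field are studied by Xu--Zhu \cite{XZ}.

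\item Litt \cite{Litt} and Pappas \cite{Pappas} study Galois actions on deformation spaces of local systems. Olsson \cite{Olsson} and Pridham \cite{Pridham} prove $p$-adic comparison theorems for pro-algebraic homotopy types. In their setting, these provide many \emph{formal} Hodge--Tate functions at the trivial representation. Theorem~\ref{t:main} identifies those that extend to $\M$.

\item Mochizuki \cite{Mochizuki} proved that the geometric pro-$p$ fundamental group with its outer Galois action determines $X$. See \cite{Yamaguchi} for solvable quotients and \cite{Wang} for a complex analogue. This group determines $\M$, so Theorem~\ref{t:torelli} implies the statement just quoted. Our hypothesis is weaker: the isomorphism $\M_X\cong\M_Y$ is not assumed to come from a homomorphism of groups, nor to be defined over $\Q_p$. We do not recover Mochizuki's description of morphisms between curves.
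\end{enumerate}

\subsection{Outlook}
Our proof uses diagonal representations in an essential way. It says nothing about the components of the character variety with irreducible residual representation. We also do not determine all equivariant automorphisms of $\M$.

\subsection{Plan of the paper}
In \S\ref{s:hitchin} we set up the Hitchin morphism and find a smooth point of it over $0\in A$. In \S\ref{s:criterion} we reduce Theorem~\ref{t:main} to the vanishing of one period, which we prove in \S\ref{s:galois}. Theorem~\ref{t:torelli} is deduced in \S\ref{s:torelli}.

\subsection{Notations}
\begin{enumerate}
\item We fix a generator of $\Z_p(1)$. By \emph{Tate's theorem} \cite{Tate} we mean that $C^{G_K}=K$, and that $H^0(G,C(i))=H^1(G,C(i))=0$ for $i\neq0$ and $G\subseteq G_K$ open.
\item We write $\Omega^i$ and $T^i$ for tensor powers of the cotangent and tangent sheaves, and $J$ for the Jacobian. We also write $A$ for the rigid affine space over $C$ attached to $A$. For $a=(a_i)\in A(C)$, the spectral curve $\Sigma_a\subseteq T^*X_C$ has the equation $\xi^n+a_2\xi^{n-2}+\dots+a_n=0$.
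\item We write $\hO$ for the completed structure sheaf on $X_{C,\proet}$, and $\nu^*$ for the pullback of analytic vector bundles to this site.
\item After a finite extension of $K$, we choose $x_0\in X(K)$. The space $\M$ and the morphism $h$ do not depend on this choice. Let $(\wt X,\wt x_0)$ be the pointed universal pro-$p$ cover of $X_C$, with deck group $\Delta$. The group $G_K$ acts compatibly on $\wt X$ and $\Delta$, fixing $\wt x_0$. We put $H=\Delta^{\mathrm{ab}}=T_pJ$. The preimage in $\wt X$ of an open $U\subseteq X_C$ is $\wt U$.
\end{enumerate}

\section{The Hitchin morphism on the character variety}\label{s:hitchin}

This section collects what we need from $p$-adic non-abelian Hodge theory. Its outcome is Corollary~\ref{c:nilpotent}.

\subsection{Spaces of representations}
Write $\Delta$ as the pro-$p$ completion of a surface group $\Gamma$. Put $\mathbf R=\Hom(\Gamma,\SL_n)$ and $\mathbf M=\mathbf R/\!/\SL_n$, over $C$. These varieties are normal, and their irreducible loci are dense. For $\mathrm{GL}_n$ this is \cite[\S11]{Simpson}, and it passes to $\SL_n$ because $\mathbf R\times\mathbb G_m^{2g}\to\Hom(\Gamma,\mathrm{GL}_n)$ is finite \'etale. The irreducible locus of $\mathbf M$ is smooth of dimension $2N$, its complement has codimension at least $2$, and over it $\mathbf R$ is a $\mathrm{PGL}_n$-torsor.

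Consider the open subspace of $\mathbf M^{\mathrm{an}}$ on which the characteristic polynomial of every $\gamma\in\Gamma$ reduces to $(z-1)^n$. This is the space of continuous pseudocharacters of $\Delta$ with trivial determinant. For an affinoid $C$-algebra $B$, the $B$-points of its preimage in $\mathbf R^{\mathrm{an}}$ are the continuous homomorphisms $\Delta\to\SL_n(B)$, see \cite{Chenevier,WE}. The space $\M$ is the component of the trivial character in this open subspace. Let $\R\subseteq\mathbf R^{\mathrm{an}}$ be the preimage of $\M$.

By the above, $\M$ and $\R$ are normal and connected. Their rings of functions therefore inject into their completed local rings, which are domains. By descent and Hartogs' theorem, $\O(\M)$ is the ring of conjugation-invariant functions on $\R$. The Galois action is given by
\[
(\sigma\rho)({}^\sigma\gamma)=\sigma(\rho(\gamma)),\qquad(\sigma f)(\sigma\rho)=\sigma(f(\rho)).
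\]
The first formula shows that the orbit map of each $C$-point is continuous.

\subsection{The canonical Higgs field}
For a continuous representation $\rho$ of $\Delta$ on a Banach space $E$ of countable type over $C$, let $V_\rho$ be the $\hO$-module on $X_{C,\proet}$ obtained by descending $E\hot\hO$ from $\wt X$. Its sections are the functions $v$ with $v(\gamma y)=\rho(\gamma)v(y)$.

By a \emph{disc cover} we mean a cover $X_C=U\cup D$, where $D$ is a finite disjoint union of small closed coordinate discs not containing $x_0$, and $U$ is the complement of the corresponding open discs. We put $W=U\cap D$.

\begin{lemma}\label{l:acyclic}
Let $B$ be an affinoid $C$-algebra.
\begin{enumerate}
\item We have $R\Gamma(\wt X,B\hot\hO)=B$. Hence $H^i(X_{C,\proet},V_\rho)=H^i_{\mathrm{cts}}(\Delta,B^r)$ for every continuous $\rho\colon\Delta\to\mathrm{GL}_r(B)$.
\item For a disc cover, each $b\in B\hot\hO(\wt W)$ is uniquely a difference $b_D-b_U$ of sections over $\wt D$ and $\wt U$ with $b_U(\wt x_0)=0$. These depend continuously on $b$.
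\end{enumerate}
\end{lemma}
\begin{proof}
The colimit of the groups $H^i(X',\mathbb F_p)$ over the finite subcovers $X'$ of $\wt X$ vanishes for $i>0$. By \cite[Theorem 5.1]{Scholze}, $R\Gamma(\wt X,\O^+/p)$ is therefore almost isomorphic to $\O_C/p$. As a Banach space, $B$ is isomorphic to a completed direct sum of copies of $C$. So (1) follows by taking direct sums, completing and inverting $p$. Part (2) follows from the Mayer--Vietoris sequence and the open mapping theorem.
\end{proof}

The next theorem applies to vector bundles on the pro-\'etale site of an open of $X_C$. It also applies to the sheaves $V_\rho$ for which $\rho$ is continuous in the operator norm, since an open subgroup then acts trivially on a lattice modulo $p$.

\begin{theorem}[{\cite[Theorems 1.0.3, 1.0.4, 1.0.7]{RC}, see also \cite[\S4]{HeuerSimpson}}]\label{t:RC}
Each such sheaf $V$ has a canonical $\hO$-linear Higgs field $\theta_V\colon V\to V\otimes\Omega(-1)$, with the following properties.
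\begin{enumerate}
\item It is functorial in $V$, local on $X_C$, and Galois equivariant. On vector bundles it is compatible with tensor products and duals.
\item A vector bundle $V$ has $\theta_V=0$ if and only if $V\cong\nu^*E$ for an analytic vector bundle $E$.
\item If $V$ is a vector bundle, then \'etale locally on $X_C$ there is an analytic Higgs bundle whose pullback is pro-\'etale locally isomorphic to $(V,\theta_V)$.
\item There is a linear map $\HT\colon\Hom(H,C)\to H^0(X_C,\Omega)(-1)$ such that for each locally analytic Banach representation $\rho$ of $H$, the field $\theta_{V_\rho}$ is obtained by applying $\HT$ to the derivative of $\rho$.
\end{enumerate}
\end{theorem}

We write $\theta_\rho$ for $\theta_{V_\rho}$. For a character $\chi$ we have $\theta_\chi=\HT(\log\chi)$. By (2), applied to unipotent representations of rank two, the kernel of $\HT$ is $H^1(X_C,\O)$. Counting dimensions, $\HT$ is surjective. By Tate's theorem it has a unique equivariant section $\omega\mapsto\lambda_\omega$. If $\omega$ is defined over $K$, then
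\begin{equation}\label{e:lambda}
\lambda_\omega({}^\sigma\gamma)=\eps(\sigma)\,\sigma(\lambda_\omega(\gamma)).
\end{equation}

For $\rho\in\R(B)$, the field $\theta_\rho$ is $B$-linear and compatible with base change in $B$, by functoriality. We regard it as a matrix of sections of $B\hot\hO\otimes\Omega$ on $\wt X$. Its value at a point $y\in\wt X(C)$ is then a matrix $\theta(y)$ of analytic functions on $\R$, with values in the cotangent space below $y$. We have
\begin{equation}\label{e:equiv}
\theta(\gamma y)=\rho(\gamma)\theta(y)\rho(\gamma)^{-1},\qquad\sigma(\theta(y))=\eps(\sigma)\,\theta(\sigma y).
\end{equation}

\subsection{The Hitchin morphism and its vector fields}
The coefficients of the characteristic polynomial of $\theta_\rho$ are $\Delta$-invariant, so they lie in $B\otimes H^0(X_C,\Omega^i)$. The trace vanishes because $\det\rho=1$. These coefficients are invariant under conjugation of $\rho$, and define the Hitchin morphism
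\[
h=(h_2,\dots,h_n)\colon\M\to A.
\]
By \eqref{e:equiv}, it pulls back elements of $K[A]$ of degree $w$ to functions of weight $w$.

Put $\mathfrak c=\bigoplus_{i=1}^{n-1}T^i$. Serre duality gives $H^1(X,\mathfrak c)=A^\vee$. Let $\ad V_\rho$ be the sheaf of trace-free $B$-linear endomorphisms of $V_\rho$. Sending $(\kappa_i)$ to the trace-free part of $\sum\kappa_i\theta_\rho^i$ defines a map $B\hot\nu^*\mathfrak c\to\ad V_\rho$. On cohomology we obtain a $B$-linear map
\begin{equation}\label{e:D}
B\otimes_KA^\vee\to H^1(X_{C,\proet},\ad V_\rho)=H^1_{\mathrm{cts}}(\Delta,\mathfrak{sl}_n(B)),\qquad\kappa\mapsto D_\kappa.
\end{equation}
The target classifies first-order deformations of $\rho$ up to conjugation.

Thus each $\kappa\in A^\vee$ defines a vector field on any affinoid open of $\R$, unique up to infinitesimal conjugation. This gives a derivation $D_\kappa$ of $\O(\M)$, and a vector field on the irreducible locus of $\M$. If $\kappa\in H^1(X,T^i)$, then $D_\kappa$ raises weights by $i$. The deformation of $V_\rho$ defined by $D_\kappa$ is locally trivial on $X_C$, so $D_\kappa h=0$. For $f\in\O(\M)$, we define
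\[
\partial f\in\O(\M)\otimes_KA\qquad\text{by}\qquad\langle\kappa,\partial f\rangle=D_\kappa f.
\]

\begin{proposition}\label{p:regular}
Let $\rho\in\R(C)$ be irreducible, and suppose that $\theta_\rho(y)$ is a regular matrix for all $y\in\wt X(C)$. Then $h$ is smooth at $\rho$. The kernel of $dh$ is spanned by the $D_\kappa$ and is Lagrangian. The hypotheses hold whenever $\Sigma_{h(\rho)}$ is smooth.
\end{proposition}
\begin{proof}
Write $V=V_\rho$ and $\theta=\theta_\rho$. By Theorem~\ref{t:RC}(3), $\theta$ is locally conjugate to a companion matrix. Hence the kernel of $[\theta,-]$ on $\ad V$ is $\nu^*\mathfrak c$. Its image consists of the trace-free $\psi$ with $\operatorname{tr}(\theta^i\psi)=0$ for $1\leq i<n$.

Let $c\in H^1(X_{C,\proet},\ad V)$ be a tangent vector, and let $V'$ be the corresponding deformation over $C[\delta]/\delta^2$. The class $c$ is represented by an extension
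\[
0\to\ad V\to E_c\to\hO\to0
\]
inside $\mathcal Hom(V,V')$. The local sections of $E_c$ over $1$ are the trivialisations $V[\delta]\cong V'$ of determinant one that lift the identity. In such a trivialisation write $\theta_{V'}=\theta+\delta\psi$. Then $\theta_{E_c}$ sends this section to $\psi$.

Suppose that $dh(c)=0$. Then $\operatorname{tr}(\theta^i\psi)=0$ for all $i$, so $\psi$ lies in the image of $[\theta,-]$. Hence $\ker\theta_{E_c}$ is an extension of $\hO$ by $\nu^*\mathfrak c$. Its Higgs field vanishes, so it is analytic by Theorem~\ref{t:RC}(2). This means that $c$ lies in the image of \eqref{e:D}. Therefore $\ker dh$ has dimension at most $N$, and so $dh$ is surjective.

The Goldman pairing of two classes $D_\kappa$ is their cup product in $H^2(X_{C,\proet},\hO)$. It comes from the analytic cohomology group $H^2(X_C,\O)=0$, so $\ker dh$ is Lagrangian.

Finally, suppose that $\Sigma_{h(\rho)}$ is smooth. Any two components of a spectral curve meet, so it is irreducible, and hence so is $\rho$. An analytic Higgs field with smooth spectral curve is everywhere regular. By Theorem~\ref{t:RC}(3), the same holds for $\theta$.
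\end{proof}

\subsection{Representations with prescribed Higgs field}

\begin{lemma}\label{l:small}
There is a neighbourhood of $0$ in $J(C)$ with the following property. Let $E=\bigoplus_{j=1}^nL_j$, where the $L_j$ lie in this neighbourhood and $\det E\cong\O$. Let $\phi$ be a trace-free Higgs field on $E$. Then for every sufficiently small $s\in C$ there is $\rho\in\R(C)$ such that $(V_\rho,\theta_\rho)$ is locally on $\wt X$ isomorphic to $\nu^*(E,s\phi)$.
\end{lemma}
\begin{proof}
Choose differentials $\omega_U,\omega_D$ and a disc cover such that $\omega_U$ has no zero on $U$ and $\omega_D$ has no zero on $D$. A line bundle close to $0$ has a transition function $\exp(b)$ with $b\in\O(W)$ small. By Lemma~\ref{l:acyclic}(2) it becomes trivial on $\wt X$, so it comes from a character of $\Delta$ (compare \cite{DW}). Thus $\nu^*E=V_{\rho_0}$ for a diagonal representation $\rho_0$ of determinant one. Such representations form an open polydisc, so $\rho_0\in\R(C)$. We regard $\phi$ as a matrix on $\wt X$.

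For $*\in\{U,D\}$, put $\lambda_*=\lambda_{\omega_*}$. Let $V_*$ be the pro-\'etale vector bundle on $*$ whose sections are the functions $v$ with
\[
v(\gamma y)=\rho_0(\gamma)\exp\big(s\lambda_*(\gamma)\phi(y)/\omega_*\big)v(y).
\]
It is a quotient of the sheaf attached to the representation $\gamma\mapsto\exp(s\lambda_*(\gamma)\phi/\omega_*)$ of $H$ on $E(*)$. By Theorem~\ref{t:RC}(4), its canonical Higgs field is $s\phi$.

On $W$, the cocycle $\lambda_D/\omega_D-\lambda_U/\omega_U$ defines an extension of $\hO$ by $\nu^*T$ with Higgs field $1-1=0$. It is analytic, hence split. So there is a section $b$ of $\nu^*T$ on $\wt W$ such that
\[
b(\gamma y)-b(y)=\lambda_D(\gamma)/\omega_D-\lambda_U(\gamma)/\omega_U.
\]
Then $\exp(sb\phi)$ is an isomorphism $V_U\to V_D$ over $W$.

By Lemma~\ref{l:acyclic}(2) and successive approximation, for small $s$ we can write $\exp(sb\phi)=g_D^{-1}g_U$. Here $g_U,g_D$ are invertible matrices on $\wt U,\wt D$ that tend to $1$ as $s\to0$. The expressions
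\[
g_*(\gamma y)\,\rho_0(\gamma)\exp\big(s\lambda_*(\gamma)\phi(y)/\omega_*\big)\,g_*(y)^{-1}
\]
glue to a function of $y\in\wt X$, hence to a constant matrix $\rho(\gamma)$. This defines a continuous representation $\rho$, and $g_*$ is an isomorphism $V_*\to V_\rho|_*$. The functions $\det g_*$ glue to a constant, so $\det\rho=1$. Since $\rho\to\rho_0$ as $s\to0$, we have $\rho\in\R(C)$.
\end{proof}

\begin{corollary}\label{c:nilpotent}
There is a point $\mu\in\M(C)$ with $h(\mu)=0$ that satisfies the hypotheses of Proposition~\ref{p:regular}. In particular, $h^*\colon C[A]\to\O(\M)$ is injective.
\end{corollary}
\begin{proof}
Let $L_0$ be an odd theta characteristic. The irreducible divisor $\{L:H^0(L_0\otimes L)\neq0\}$ in $J_C$ passes through $0$. For $L$ in it, there are non-zero sections $s_\pm$ of $L_0\otimes L^{\pm1}$. For general $L$, the product $s_+s_-$ is a general differential, so $s_+$ and $s_-$ have no common zero. We choose such an $L$ close to $0$. The Higgs field
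\[
\begin{pmatrix}s_+s_-&-s_+^2\\ s_-^2&-s_+s_-\end{pmatrix}
\]
on $L\oplus L^{-1}$ is nilpotent and vanishes nowhere. Apply Lemma~\ref{l:small} to its $(n-1)$-st symmetric power. We get $\rho$ such that $\theta=\theta_\rho$ is everywhere regular nilpotent.

A subrepresentation of rank $0<j<n$ would give a $\theta$-stable subbundle, necessarily $\ker\theta^j$. The line bundles $Q_i=\ker\theta^i/\ker\theta^{i-1}$ satisfy $Q_{i+1}\cong Q_i\otimes\Omega$, and their product is trivial. Hence
\[
\det(\ker\theta^j)^{-n}\cong\nu^*\Omega^{nj(n-j)/2}.
\]
So a positive power of $\Omega$ would be trivial on $\wt X$. This power has two linearly independent sections, contradicting Lemma~\ref{l:acyclic}(1). Thus $\rho$ is irreducible.
\end{proof}

\section{A criterion for factoring through the Hitchin base}\label{s:criterion}

In this section we show that a Hodge--Tate function $f$ lies in $K[A]$ as soon as $\partial f$ satisfies one linear relation. We fix the following data.
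\begin{enumerate}
\item Distinct integers $d_1,\dots,d_n$ with $\sum d_j=0$ and $d_1=1$. For a character $\chi$ of $H$ we put $\rho_\chi=\diag(\chi^{d_1},\dots,\chi^{d_n})$.
\item A differential $\omega$ with simple zeros, and two of its zeros $x_1,x_2$. We write $Z$ for the set of all zeros, and put $c_1=1$, $c_2=-1$.
\item A disc cover with $D=D_1\sqcup D_2$, where $D_i$ is centred at $x_i$ and contains no other point of $Z$. We write $W=W_1\sqcup W_2$.
\item A character $\chi_0\colon H\to C^\times$ with $\theta_{\chi_0}=t_0\omega$ and $t_0\neq0$. We put $a_0=h(\rho_{\chi_0})$.
\end{enumerate}

For $a$ close to $a_0$, the curve $\Sigma_a$ splits over $W$ into $n$ sheets, the $j$-th of which is close to the section $d_jt_0\omega$. Consider the function on $\Sigma_a|_W$ with value $c_id_j$ on the $j$-th sheet over $W_i$. As a \v Cech cocycle it has a class
\[
\kappa(a)\in H^1(\Sigma_a,\O)/H^1(X_C,\O)=H^1(X_C,\mathfrak c)=A^\vee\otimes_KC.
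\]
This is an analytic function of $a$ on a polydisc around $a_0$.

\begin{proposition}\label{p:criterion}
Let $f\in\O(\M)$ have weight $w$. Suppose that $\langle\kappa(h),\partial f\rangle=0$ in the local ring of $\R$ at $\rho_{\chi_0}$. Then $f=P\circ h$ for some $P\in K[A]$ of degree $w$.
\end{proposition}

We first treat the analogous relation for polynomials on $A$. The monodromy argument is standard Picard--Lefschetz theory; see \cite{Baraglia} for a more precise description of the monodromy.

\begin{lemma}\label{l:periods}
If $P\colon A\to A$ is a polynomial map over $C$ with $\langle\kappa(a),P(a)\rangle=0$ near $a_0$, then $P=0$.
\end{lemma}
\begin{proof}
The Taylor expansion of $\kappa(a)$ at $a_0$ is obtained by solving formally for the $n$ sheets and taking residues at $x_1$ and $x_2$. So the hypothesis is a collection of algebraic identities. We transport them along a field isomorphism $C\cong\mathbb C$, and work with complex curves. The $W_i$ become small annuli.

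Serre duality identifies $A$ with the space of differentials on a smooth curve $\Sigma_a$ whose trace to $X$ is zero. Thus $P$ defines a holomorphic family $\eta_a$ of such differentials. Up to a non-zero constant, $\langle\kappa(a),P(a)\rangle$ is the period of $\eta_a$ along
\[
\gamma_a=\sum_{i,j}c_id_j\cdot(\text{the circle around $x_i$ on the $j$-th sheet}).
\]
Since $\sum d_j=0$, this cycle lies in $\mathbb H_a:=\ker(H_1(\Sigma_a,\Q)\to H_1(X,\Q))$. For $q\in H^0(X,\Omega^2)$ we have
\[
\langle\kappa(a_0),q\rangle=\pm t_0^{-1}\big(\Res_{x_1}(q/\omega)-\Res_{x_2}(q/\omega)\big).
\]
This is non-zero when $q/\omega$ has simple poles exactly at $x_1$ and $x_2$. Hence $\gamma_a\neq0$ for $a$ near $a_0$.

Let $\mathcal D\subseteq A$ be the locus of singular spectral curves. The germs of flat sections of $\mathbb H$ on which the period of $\eta$ vanishes identically form a local subsystem on $A\setminus\mathcal D$, and we have seen that it is non-zero. If $\mathbb H$ is irreducible, then all periods of $\eta_a$ vanish and so $P=0$. It remains to prove irreducibility.

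Suppose that $(g,n)\neq(2,2)$, so that $\Omega^n$ is very ample. Consider the pairs $(a,y)$ with $y=(x,\xi)$ a singular point of $\Sigma_a$. For $n\geq3$ they form an affine bundle over $T^*X$. For $n=2$ we have $\xi=0$, and they form a vector bundle over $X$. In both cases they form an irreducible variety of dimension $N-1$. It contains pairs for which $y$ is a node, as one sees from unions of sections. Hence $\mathcal D$ is an irreducible hypersurface whose general member is nodal.

A node $(x,\xi)$ gives a smooth branch of $\mathcal D$, with tangent hyperplane $\sum_i\dot a_i(x)\xi^{n-i}=0$. This hyperplane determines $(x,\xi)$. So the general member of $\mathcal D$ has exactly one node. The monodromy group is therefore generated by the transvections in a set of vanishing cycles, which lie in $\mathbb H_a$ and are all conjugate up to sign.

The total space of the family of all spectral curves is an affine bundle over $T^*X$. By the global invariant cycle theorem \cite[4.1.1]{Deligne}, the invariants in $H^1(\Sigma_a,\Q)$ come from $X$. Thus $\mathbb H_a$ has no invariants. A non-zero subrepresentation consequently contains a vector moved by some transvection, hence a vanishing cycle, hence all vanishing cycles. These span $\mathbb H_a$, since their orthogonal complement consists of invariants.

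If $(g,n)=(2,2)$, write $X$ as $y^2=F(z)$ and $a_2=Q(z)\,dz^2/y^2$ with $\deg Q\leq2$. Then $\mathbb H_a$ is the first homology of the genus three curve $u^2=-F(z)Q(z)$. Moving one root of $Q$ around the other seven branch points gives seven transvections. Their vanishing cycles span $\mathbb H_a$ and have pairwise non-zero intersection numbers. So $\mathbb H$ is irreducible in this case too.
\end{proof}

Let $\mu$ be as in Corollary~\ref{c:nilpotent}. Choose a closed polydisc $\mathcal N\subseteq\M$ centred at $\mu$, with coordinates $(a,y)$ such that $h(a,y)=a$ and such that the $D_\kappa$ span the same module as the $\partial/\partial y_i$. There is an open subgroup $G\subseteq G_K$ with $G\mu\subseteq\mathcal N(C)$.

\begin{lemma}\label{l:algebraise}
Let $F=(F_1,\dots,F_r)$ be a non-zero tuple of Hodge--Tate functions, of weights $w_1,\dots,w_r$. Then there is a non-zero $P\in C[A]^r$ such that $P\circ h$ is a linear combination of the iterated derivatives $D_{\kappa_1}\cdots D_{\kappa_l}F$, $l\geq0$, with coefficients in $\operatorname{Frac}\O(\M)$.
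\end{lemma}
\begin{proof}
Let $\mu'=(0,y')$ be a point of $\mathcal N$. Let $Q(\mu')\subseteq C[[a]]^r$ be the submodule generated by the coefficients of the expansion of $F$ in powers of $y-y'$. It is the smallest submodule $Q$ with $F\in\hO_{\M,\mu'}\cdot Q$, so it is independent of the choice of coordinates $y$.

It is also independent of $\mu'$. Indeed, the Taylor coefficients at one centre are convergent linear combinations of those at another. So they span the same subspace modulo each power of $(a)$, and submodules of $C[[a]]^r$ are closed. Write $Q$ for this common submodule.

Let $G_K$ act on $C[[a]]$ so that $h^*$ is equivariant, and twist the action on the $j$-th factor of $C[[a]]^r$ by $\eps^{-w_j}$. Then $\sigma Q(\mu)=Q(\sigma\mu)$ for $\sigma\in G$. Thus $Q$ is $G$-stable. Each quotient of $C[[a]]^r$ by a power of $(a)$ is a finite sum of Tate twists of $C$. By Tate's theorem, a $G$-stable subspace of such a sum is graded by the twist. Hence $Q$ contains the homogeneous components of its elements. These are polynomials, because the coordinates on $A$ have positive degree. As $F\neq0$, we find a non-zero polynomial $P\in Q$.

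The submodule of $\hO_{\M,\mu}^{\,r}=C[[a,y]]^r$ generated by the iterated derivatives of $F$ is closed and stable under the $\partial/\partial y_i$. By Taylor's formula it contains $Q$, hence $P\circ h$. So $P\circ h$ lies in the span of these derivatives over $\operatorname{Frac}\hO_{\M,\mu}$. All the vectors involved are defined over the subfield $\operatorname{Frac}\O(\M)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:criterion}]
Suppose that $\partial f\neq0$. In a homogeneous basis of $A$, its coordinates are Hodge--Tate functions. Let $P\colon A\to A$ be the polynomial map given by Lemma~\ref{l:algebraise} for $F=\partial f$.

Near $\rho_{\chi_0}$, each $D_\kappa$ extends to a vector field on $\R$ that kills $h$, and hence kills $\kappa(h)$. Differentiating the hypothesis shows that $\kappa(h)$ annihilates all iterated derivatives of $\partial f$. The local ring of $\R$ at $\rho_{\chi_0}$ is a domain containing $\O(\M)$. We conclude that $\langle\kappa(h),P\circ h\rangle=0$ near $\rho_{\chi_0}$.

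By Corollary~\ref{c:nilpotent}, $h$ is smooth on a dense Zariski open subset of $\R$. So the image of any neighbourhood of $\rho_{\chi_0}$ contains an open subset of $A$. Hence $\langle\kappa(a),P(a)\rangle=0$ identically, which contradicts Lemma~\ref{l:periods}.

Thus $\partial f=0$, and $f|_{\mathcal N}=P_0\circ h$ for a power series $P_0$ in $a$. Comparing the expansions at $\mu$ and $\sigma\mu$ gives $\sigma P_0=\eps(\sigma)^wP_0$ for $\sigma\in G$. By Tate's theorem, $P_0$ is a homogeneous polynomial of degree $w$. The identity $f=P_0\circ h$ extends to $\M$. Since $h^*$ is injective and $G_K$-equivariant, the coefficients of $P_0$ lie in $C^{G_K}=K$.
\end{proof}

\section{Kummer cocycles and the proof of the main theorem}\label{s:galois}

We now verify the hypothesis of Proposition~\ref{p:criterion}. Since $h^*$ is injective, it suffices to prove Theorem~\ref{t:main} over a finite extension of $K$. So we may enlarge $K$ freely.

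\subsection{The choice of a differential}
Put $H_\Q=H\otimes\Q_p$, and let $H_0\subseteq H_\Q$ be the intersection of the kernels of all $\lambda_\omega$. This is a subrepresentation with Hodge--Tate weight zero only.

\begin{lemma}\label{l:choice}
After a finite extension of $K$, there are $\omega\in H^0(X,\Omega)$ and $x_0\in X(K)$ with the following properties.
\begin{enumerate}
\item The zeros of $\omega$ are simple and different from $x_0$. Two of them, $x_1$ and $x_2$, are conjugate over a ramified quadratic extension $K'$ of $K$. The others are $K$-rational.
\item The kernel of $\lambda_\omega$ on $H_\Q$ is $H_0$.
\item Let $(m_x)_{x\in Z}$ be integers indexed by the zeros, with $m_{x_1}\neq m_{x_2}$. Then the Kummer class of $\sum m_x(x-x_0)\in J(K')$ has non-zero image in $H^1(K',H_\Q/H_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
There is a differential $\omega_0$ with one double zero and all other zeros simple. For non-hyperelliptic $X$, take a general tangent hyperplane of the canonical curve. For hyperelliptic $X$, take a general differential vanishing at a Weierstrass point. Enlarge $K$ so that $H_\Q$ is semistable, and so that $\omega_0$, its zeros, and a further point $x_0$ are rational.

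For $\omega$ near $\omega_0$, the simple zeros are given by convergent power series over $K$. The two remaining zeros $x_1,x_2$ are the roots of a quadratic polynomial whose discriminant is also such a power series. Since $\Omega$ has no base points, the discriminant has non-zero differential at $\omega_0$. So there are $K$-rational $\omega_1$, arbitrarily close to $\omega_0$, at which it has odd valuation.

Fix such an $\omega_1$, and a basis $e_1,\dots,e_g$ of $H^0(X,\Omega)$ consisting of sufficiently small vectors. Let the $z_i$ be integers of a finite unramified extension of $K$. Then
\[
\omega=\omega_1+\sum z_ie_i
\]
satisfies (1) over that extension. Moreover, $x_1-x_2\in J(C)$ is non-zero. If $\omega_1$ is close enough to $\omega_0$, it lies in a neighbourhood of $0$ on which the logarithm is injective.

For $v\in H_\Q/H_0$ non-zero, $\lambda_\omega(v)$ is a non-zero affine linear function of $z$. Scale it to have Gauss norm one, and reduce it modulo the maximal ideal of $\O_C$. Up to a scalar, the result is a locally constant function of $v$ in the compact space $\mathbb P(H_\Q/H_0)$. So only finitely many reductions occur. Choose $z$ whose image in $\overline{\mathbb F}_p^{\,g}$ is not a zero of any of them, and adjoin the $z_i$ to $K$. Now (1) and (2) hold.

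For (3), subtract the conjugate under $\operatorname{Gal}(K'/K)$. This reduces us to the point $x_1-x_2$. Its Kummer class in $H^1(K',H_\Q)$ is the image of $\log(x_1-x_2)$ under the Bloch--Kato exponential \cite[Examples 3.10.1 and 3.11]{BK}. As $H_0$ has Hodge--Tate weight zero, $H_\Q$ and $H_\Q/H_0$ have the same tangent space $D_{\mathrm{dR}}/\mathrm{Fil}^0$. By \cite[Corollary 3.8.4]{BK}, the kernel of the exponential for $H_\Q/H_0$ is the image of
\[
D_{\mathrm{cris},K'}(H_\Q/H_0)^{\varphi=1}\subseteq D_{\mathrm{st},K'}(H_\Q/H_0)=D_{\mathrm{st},K}(H_\Q/H_0).
\]
The last equality holds because $H_\Q/H_0$ is semistable and $K'/K$ is totally ramified. Thus $\operatorname{Gal}(K'/K)$ acts trivially on the kernel. But it acts by the sign character on $\log(x_1-x_2)\neq0$.
\end{proof}

From now on we use these $\omega,x_0,x_1,x_2$, and put $\lambda=\lambda_\omega$ and $G=G_{K'}$. We choose the discs $D_i$ of \S\ref{s:criterion} over $K'$.

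For each $x\in Z$, fix a lift $\wt x\in\wt X(C)$, and define $k_x(\sigma)\in\Delta$ by $\sigma\wt x=k_x(\sigma)\wt x$ for $\sigma\in G$. The abelian subcovers of $\wt X$ are pulled back from $J$. So the image of $k_x$ in $H$ is a Kummer cocycle of $x-x_0$, up to a sign independent of $x$.

\subsection{The key calculation}
The characters of $H$ form an open polydisc, and the logarithm maps it onto $\Hom(H,C)$. Let $\cL$ be the identity component of the preimage of the line $C\lambda$. It is a $p$-divisible rigid group in the sense of Fargues \cite{Fargues}. Define
\[
t\colon\cL\to\mathbb A^1\qquad\text{by}\qquad\log\chi=t(\chi)\lambda.
\]
This is an \'etale homomorphism whose kernel consists of characters of finite order. Over each closed disc around $0$, the identity component of the preimage is a finite \'etale Galois cover of the disc.

By \eqref{e:lambda}, $\cL$ is $G$-stable and $\sigma t=\eps(\sigma)t$. We have $\theta_\chi=t(\chi)\omega$ on $\cL$. We put $\cL^*=\{t\neq0\}$, which is connected. For $e\in H$, we write $[e]$ for the function $\chi\mapsto\chi(e)$.

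\begin{lemma}\label{l:key}
\begin{enumerate}
\item The only $G$-stable coherent ideals on $\cL^*$ are $0$ and $\O_{\cL^*}$.
\item Let $k\colon G\to H$ be a continuous cocycle and $j\in\Z$. Suppose that some non-zero $F\in\O(\cL^*)$ satisfies $\sigma F=\eps(\sigma)^j[k(\sigma)]F$ for all $\sigma\in G$. Then $k$ has trivial class in $H^1(G,H_\Q/H_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The zero set of a non-zero coherent ideal is discrete. If it is $G$-stable, then each of its points $\chi$ has a compact and discrete orbit, hence an open stabiliser. Since $t(\sigma\chi)=\eps(\sigma)^{-1}\sigma(t(\chi))$, Tate's theorem gives $t(\chi)=0$. This proves (1).

For (2), the composite $\lambda\circ k$ is a cocycle with values in $C(1)$. By Tate's theorem, there is $b\in C$ with
\[
\lambda(k(\sigma))=\eps(\sigma)\sigma(b)-b.
\]
On a small disc around the identity, $t$ is a coordinate and $[e]=\exp(\lambda(e)t)$. So on this disc we have $\sigma(\exp(bt))=[k(\sigma)]\exp(bt)$. It follows that the Laurent series $F\exp(-bt)$ transforms by $\eps^j$. By Tate's theorem it is a multiple of $t^j$, and it is non-zero as $\cL^*$ is connected.

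Dividing $F$ by this monomial, we obtain $F_0\in\O(\cL^*)$ that equals $\exp(bt)$ near the identity. The equation $dF_0=bF_0\,dt$ holds on all of $\cL^*$. It shows that $F_0$ extends across the other zeros of $t$. The identity $F_0(\chi\chi')=F_0(\chi)F_0(\chi')$ holds near the origin of $\cL\times\cL$, hence everywhere. Thus $F_0$ is a homomorphism $\cL\to\mathbb G_m$.

By Pontryagin duality, there is $e\in H$ such that $F_0=[e]$ on $\ker t\subseteq\Hom(H,\mu_{p^\infty})$. Then $F_0/[e]$ descends along $t$ to an entire function without zeros, which is constant. Differentiating at the identity gives $b=\lambda(e)$. By \eqref{e:lambda}, this implies
\[
\lambda\big(k(\sigma)-{}^\sigma e+e\big)=0.
\]
Since $\ker\lambda=H_0$, this proves (2).
\end{proof}

\subsection{Regluing}
Let $\mathcal T\subseteq\R$ be the closed subspace of diagonal representations. As $d_1=1$, the map $\chi\mapsto\rho_\chi$ is a closed immersion $\cL\to\mathcal T$. Let $I$ be the ideal of $\cL$ in $\R$. For $r\geq1$, let $\O_r$ be the restriction of $\O_\R/I^r$ to $\cL^*$.

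\begin{construction}\label{con:tau}
We define a $G$-equivariant $\Z$-grading on $\O_r$. Let $B$ be the sections of $\O_r$ over an affinoid open of $\cL^*$, and let $\rho$ be the tautological representation over $B$. Then $\theta_\rho\equiv t\omega\diag(d_j)$ modulo $I$. Since $t\omega$ is invertible on $W$ and $I$ is nilpotent in $B$, the characteristic polynomial of $\theta_\rho$ splits over $W$. Let $\pi_1,\dots,\pi_n$ be the projections of $V_\rho|_W$ onto the corresponding eigenlines. For a variable $s$, put
\[
S=\sum_js^{d_j}\pi_j,\qquad S_0=\diag(s^{d_1},\dots,s^{d_n}).
\]
Then $S\equiv S_0$ modulo $I$, and $\det S=1$.

There are unique invertible matrices $g_U$ on $\wt U$ and $g_i$ on $\wt D_i$, whose entries are Laurent polynomials in $s$ over $B\hot\hO$, such that
\[
g_i=g_US^{c_i}\ \text{ on }\wt W_i,\qquad g_U(\wt x_0)=1.
\]
Indeed, modulo $I$ we take $g_U=1$ and $g_i=S_0^{c_i}$, and we lift this solution along the powers of $I$ by Lemma~\ref{l:acyclic}(2). By Lemma~\ref{l:acyclic}(1), any two solutions of the first equation differ by left multiplication with a matrix that is constant on $\wt X$. This gives uniqueness. The same argument shows that $g_U$ and $g_i$ have determinant one.

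For $\gamma\in\Delta$, the matrices $g_*(\gamma y)\rho(\gamma)$ also solve the first equation. Hence
\[
g_*(\gamma y)\rho(\gamma)=\rho_s(\gamma)g_*(y),\qquad\text{where }\rho_s(\gamma):=g_U(\gamma\wt x_0)\rho(\gamma).
\]
So for each $s\in C^\times$ we get a continuous representation $\rho_s\equiv\rho$ modulo $I$. The $g_*$ are local isomorphisms $V_\rho\to V_{\rho_s}$, and therefore
\begin{equation}\label{e:reglue}
\theta_{\rho_s}=g_*\theta_\rho\,g_*^{-1}.
\end{equation}

The representation $\rho_s$ is classified by an algebra endomorphism $\tau_s$ of $B$ that is the identity modulo $I$. By \eqref{e:reglue} and uniqueness, $(\rho_s)_{s'}=\rho_{ss'}$. The construction is compatible with base change, so $\tau_s\tau_{s'}=\tau_{ss'}$.

Locally, an element $b\in B$ is an analytic function of the matrix entries of $\rho$ on generators of $\Gamma$. These entries change by nilpotent Laurent polynomials in $s$. By Taylor's formula, $\tau_s(b)$ is thus a Laurent polynomial in $s$. We obtain a grading
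\[
\O_r=\bigoplus_{m\in\Z}\O_r[m],
\]
with $\tau_s$ acting on $\O_r[m]$ by $s^m$. The group $G$ fixes $\omega$, $\wt x_0$ and the discs. By uniqueness, $\sigma\tau_s=\tau_{\sigma(s)}\sigma$. Hence $G$ preserves each $\O_r[m]$.
\end{construction}

Next we compute both actions on the conormal sheaf. For $x\in Z\cup\{x_0\}$, fix a $K'$-rational basis of the cotangent space at $x$. For $i\neq j$, let $u_x^{ij}\in\O(\R)$ be the $(i,j)$-entry of $\theta(\wt x)$. These functions vanish on $\mathcal T$.

\begin{lemma}\label{l:coordinates}
Along $\cL^*$, the functions $u_x^{ij}$ generate the ideal of $\mathcal T$ in $\R$.
\end{lemma}
\begin{proof}
As $\mathcal T$ is smooth, it suffices to show that their common zero locus has the same tangent space as $\mathcal T$ at each $\rho_\chi$ with $t(\chi)\neq0$. Under conjugation by diagonal matrices, the tangent space of $\R$ splits into that of $\mathcal T$ and the root spaces $Z^1(\Delta,\chi^{d_i-d_j})$. The differential of $u_x^{ij}$ vanishes on all summands except the $(i,j)$-th.

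Let $z$ lie in that summand, and suppose that $du_x^{ij}(z)=0$ for all $x\in Z\cup\{x_0\}$. Let $E_{ij}$ be the elementary matrix. For $c\in C^\times$, the representation $(1+czE_{ij})\rho_\chi$ is diagonally conjugate to $\rho':=(1+zE_{ij})\rho_\chi$. So the value of $u_x^{ij}$ on it is $c\,u_x^{ij}(\rho')$. Differentiating at $c=0$, we find that $u_x^{ij}(\rho')=0$.

By functoriality, $\theta_{\rho'}$ differs from $t(\chi)\omega\diag(d_l)$ only in the $(i,j)$-entry. It therefore vanishes above each zero of $\omega$. By Theorem~\ref{t:RC}(3), the quotient $\theta_{\rho'}/(t(\chi)\omega)$ is an endomorphism of $V_{\rho'}$. By Lemma~\ref{l:acyclic}(1), it is a constant matrix that commutes with $\rho'$. Evaluating at $\wt x_0$ shows that this matrix is $\diag(d_l)$. Hence $\rho'$ is diagonal, and $z=0$.
\end{proof}

For $x\in Z$, the whole matrix $\theta(\wt x)$ vanishes on $\cL$. Put $c_{x_i}=c_i$, and $c_x=0$ for the other zeros. Then \eqref{e:equiv} and \eqref{e:reglue} give, modulo $I^2$,
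\begin{equation}\label{e:u}
\sigma u_x^{ij}\equiv\eps(\sigma)\,[k_x(\sigma)]^{d_i-d_j}\,u_x^{ij},\qquad\tau_su_x^{ij}\equiv s^{c_x(d_i-d_j)}u_x^{ij}.
\end{equation}
The functions $u_{x_0}^{ij}$ transform by $\eps$ under $G$, and are fixed by $\tau_s$.

By Lemma~\ref{l:coordinates}, the quotient of $I/I^2$ by all these sections is the conormal sheaf of $\cL^*$ in $\mathcal T$. The $\tau_s$ act trivially on it, because $S=S_0$ and $g_U=1$ when $\rho$ is diagonal. It is generated by the composites of the logarithm of $\mathcal T$ with the linear forms that vanish on the Lie algebra of $\cL$. These linear forms make up a $G$-stable subspace of $(H\otimes C)^{n-1}$. By the Hodge--Tate decomposition, they have a basis whose members transform by $1$ or $\eps$.

\subsection{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:integrable}}\label{s:proof}

\begin{proposition}\label{p:invariant}
If $f\in\O(\M)$ has weight $w$, then its image in $\O_r$ is fixed by all $\tau_s$.
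\end{proposition}
\begin{proof}
Each $I^l/I^{l+1}$ is a quotient of $(I/I^2)^{\otimes l}$. By \eqref{e:u} and the discussion following it, we can therefore refine the $I$-adic filtration on $\O_r$ to a finite filtration, stable under $G$ and the $\tau_s$, with the following property. Each graded piece is a coherent sheaf on $\cL^*$, generated by one global section $u$ such that
\[
\sigma u=\eps(\sigma)^j\Big[\sum_{x\in Z}m_xk_x(\sigma)\Big]u,\qquad\tau_su=s^{m_{x_1}-m_{x_2}}u
\]
for some integers $j$ and $m_x$. The annihilator of $u$ is $G$-stable. By Lemma~\ref{l:key}(1), each graded piece is zero or free on $u$.

Write $f=\sum f_m$ with $f_m\in\O_r[m]$. Each $f_m$ transforms by $\eps^w$ under $G$. Suppose that $f_m\neq0$, and consider the smallest step of the filtration that contains it. The image of $f_m$ in the corresponding graded piece is $Fu$, with $F\in\O(\cL^*)$ non-zero. We then have
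\[
m=m_{x_1}-m_{x_2},\qquad\sigma F=\eps(\sigma)^{w-j}\Big[-\sum_{x\in Z}m_xk_x(\sigma)\Big]F.
\]
By Lemma~\ref{l:key}(2), the Kummer class of $\sum m_x(x-x_0)$ vanishes in $H^1(G,H_\Q/H_0)$. By Lemma~\ref{l:choice}(3), this forces $m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Injectivity is part of Corollary~\ref{c:nilpotent}. Let $f$ have weight $w$. We differentiate Construction~\ref{con:tau} at $s=1$. Let $b_U,b_i$ be the derivatives of $g_U,g_i$, and let $z$ be the cocycle of the resulting first-order deformation of $\rho$. Then
\[
b_i-b_U=c_i\sum_jd_j\pi_j\ \text{ on }\wt W_i,\qquad z(\gamma)=b_*(\gamma y)-\rho(\gamma)b_*(y)\rho(\gamma)^{-1}.
\]
Up to sign, the class of $z$ in $H^1(X_{C,\proet},\ad V_\rho)$ is thus the \v Cech class of $c_i\sum_jd_j\pi_j$. This endomorphism is trace-free. It is obtained by substituting $\theta_\rho$ for $\xi$ in the cocycle that defines $\kappa(h)$. So the class of $z$ is $\pm D_{\kappa(h)}$.

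Choose any $\chi_0\in\cL^*(C)$. Differentiating the identity $\tau_sf=f$ of Proposition~\ref{p:invariant} now gives $\langle\kappa(h),\partial f\rangle\in I^r$ in the local ring of $\R$ at $\rho_{\chi_0}$. This holds for all $r$, so this element is zero by Krull's intersection theorem. By Proposition~\ref{p:criterion}, $f$ comes from an element of $K[A]$ of degree $w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:integrable}]
By Theorem~\ref{t:main}, the algebra in question is $h^*K[A]$. By Corollary~\ref{c:nilpotent}, the locus of $\M$ with smooth spectral curve is Zariski open and dense. By Proposition~\ref{p:regular}, the fibres of $h$ are Lagrangian there. So the components of $h$ Poisson commute.
\end{proof}

\section{Application to the Torelli problem}\label{s:torelli}

Assume that $(g,n)\neq(2,2)$. Put $A_n=H^0(X,\Omega^n)\subseteq A$, and let $X^\vee\subseteq A_n$ be the locus of sections with a multiple zero. This is the cone over the dual hypersurface of the $n$-canonical embedding of $X$. In particular, it is irreducible. We recover it from $h$.

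\begin{proposition}\label{p:critical}
Let $\mathcal C\subseteq\M(C)$ be the set of points at which $h$ is not smooth. Then the Zariski closure of $h(\mathcal C)\cap A_n(C)$ is $X^\vee_C$.
\end{proposition}
\begin{proof}
If $b\in A_n(C)$ has simple zeros, then the curve $\xi^n+b=0$ is smooth. So $b\notin h(\mathcal C)$ by Proposition~\ref{p:regular}.

For the other inclusion, let $\omega$ be a differential with simple zeros. Then $\omega^n\in X^\vee(C)$. Consider the $b\in X^\vee(C)$ that are close to $\omega^n$ and have at least one simple zero. They are Zariski dense in $X^\vee_C$.

Such a $b$ has $n$ zeros, counted with multiplicity, near each zero of $\omega$. Write $\operatorname{div}(b)=Z_1+\dots+Z_n$, where each $Z_j$ contains one point from each of these clusters. The line bundles $\O(Z_j)\otimes\Omega^{-1}$ are close to $0$, and their product is trivial. We can therefore find line bundles $L_j$ close to $0$, indexed by $j\in\Z/n$, with
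\[
L_{j+1}\otimes L_j^{-1}\otimes\Omega\cong\O(Z_j),\qquad\bigotimes_jL_j\cong\O.
\]
Sections with divisors $Z_j$ define maps $L_j\to L_{j+1}\otimes\Omega$. After rescaling one of them, they form a Higgs field $\phi$ on $\bigoplus L_j$ with characteristic polynomial $\xi^n+b$. A multiple zero $x$ of $b$ lies in two of the $Z_j$, so $\phi(x)$ has corank at least $2$.

For all small $s\neq0$, Lemma~\ref{l:small} gives $\rho\in\R(C)$ with $h(\rho)=s^nb$, such that $\theta_\rho(\wt x)$ has corank at least $2$ at a lift $\wt x$ of $x$. Since $b$ has a simple zero, $\xi^n+s^nb$ is irreducible by Eisenstein's criterion. Hence $\rho$ is irreducible, and $\R\to\M$ is smooth at $\rho$. The function $h_n(x)=\pm\det\theta(\wt x)$ has vanishing differential at $\rho$, because of the corank. So $h$ is not smooth at $\rho$. The Zariski closure in question thus contains the line through $b$.
\end{proof}

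\begin{proof}[Proof of Theorem~\ref{t:torelli}]
Let $\alpha\colon\M_X\to\M_Y$ be an equivariant isomorphism. Comparing dimensions, $Y$ also has genus $g$. By Theorem~\ref{t:main}, $\alpha$ induces an isomorphism of graded $K$-algebras $K[A_Y]\to K[A_X]$. This gives an isomorphism $\bar\alpha\colon A_X\to A_Y$ with $h\circ\alpha=\bar\alpha\circ h$.

The subspace $A_n$ is the common zero locus of the homogeneous functions of positive degree less than $n$. Its linear forms are the restrictions of the functions of degree $n$. Hence $\bar\alpha$ restricts to a $K$-linear isomorphism
\[
H^0(X,\Omega^n)\to H^0(Y,\Omega^n).
\]
By Proposition~\ref{p:critical}, it carries $X^\vee$ onto $Y^\vee$. By projective biduality, the dual isomorphism of projective spaces carries the $n$-canonical image of $X$ onto that of $Y$. It is defined over $K$, so it gives an isomorphism $X\cong Y$ over $K$.
\end{proof}

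\end{document}
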